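\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}

\title[Automatic continuity for unitary groups]{Automatic continuity for unitary groups of von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the unitary group of a properly infinite or McDuff von Neumann algebra with separable predual has no discontinuous homomorphisms to separable groups. For an injective algebra, this property holds exactly when there is no finite type~I summand. For the free group factors, it fails.
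\end{abstract}

\maketitle

\section{Introduction}

A topological group has the \emph{automatic continuity property} if all of its homomorphisms to separable topological groups are continuous. Tsankov~\cite{T} established this property for the unitary group of $\ell^2$ with the strong operator topology, and other proofs were later given by Sabok~\cite{S} and Rosendal--Suarez~\cite{RSu}. It is natural to ask for which von Neumann algebras $M$ the same is true of the unitary group $U(M)$. Throughout, von Neumann algebras are complex and have separable predual, and $U(M)$ carries the strong operator topology, in which it is a Polish group.

The closest earlier result beyond $B(\ell^2)$ that we know of is due to Dowerk--Thom~\cite{DT}. They proved that homomorphisms from the projective unitary group of a finite factor to a Polish group are continuous provided that the target is SIN, that is, has a basis of conjugation-invariant identity neighborhoods. Chand--Robert~\cite{CR} obtained $C^*$-algebraic versions under the same restriction. It is a serious restriction: it excludes $S_\infty$, $U(\ell^2)$, and most groups of homeomorphisms or isometries.

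Let $R$ denote the hyperfinite II$_1$ factor. Our main result is the following.

\begin{theorem}\label{th:main}
Let $M=M_\infty\oplus M_{\mathrm{fin}}$, where $M_\infty$ is properly infinite, $M_{\mathrm{fin}}$ is finite, and $M_{\mathrm{fin}}\cong M_{\mathrm{fin}}\vt R$. Either summand may be zero. Then $U(M)$ has the automatic continuity property.
\end{theorem}

Besides $B(\ell^2)$, this covers all factors of type II$_\infty$ or III and all McDuff II$_1$ factors, in particular $R$ itself.

The proof does not use generic elements. For properly infinite algebras, two diagonal arguments suffice. For type II$_1$ algebras, the same arguments give continuity in the rank metric and on subgroups with a large commutant. The main new ingredient is algebraic: up to an error of arbitrarily small rank, every element of a McDuff algebra has the form $ab-ba$, where $a$ and $b$ each commute with a copy of $R$ (Lemma~\ref{l:dense}). From this we deduce that every homomorphism to a Polish group has analytic graph.

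It follows from the theorem that every representation of the abstract group $U(R)$ by unitaries on a separable Hilbert space is continuous. Since $U(R)$ is extremely amenable (Giordano--Pestov~\cite{GP}), each of its actions by homeomorphisms of a non-empty compact metrizable space fixes a point. For injective algebras, the theorem settles the question completely.

\begin{cor}\label{c:injective}
Let $M$ be injective. Then $U(M)$ has the automatic continuity property if and only if $M$ has no non-zero finite type~I summand.
\end{cor}

One would like to delete the word ``injective'' here, but there is a cohomological obstruction. For a finite algebra $N$, write $\Aff(N)$ for the algebra of operators affiliated with $N$.

\begin{prop}\label{p:der}
Let $M$ be a II$_1$ factor such that $U(M)$ has the automatic continuity property. Then every derivation $M\to\Aff(M\vt M^{\mathrm{op}})$ is inner, and the first $L^2$-Betti number $\beta_1^{(2)}(M)$ of Connes--Shlyakhtenko vanishes.
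\end{prop}

This is a short deduction from a theorem of Popa--Vaes~\cite{PV}. Recently, Huang, Kudaybergenov, Sukochev, and Yan~\cite{HKSY} proved that $\beta_1^{(2)}(L(\F_n))=\infty$ for every integer $n\ge2$. Hence \emph{the unitary groups of these free group factors do not have the automatic continuity property}. The discontinuous homomorphisms obtained in this way are trivial on scalars, so the SIN hypothesis in \cite{DT} cannot be removed for all II$_1$ factors. In the other direction, Theorem~\ref{th:main} and Proposition~\ref{p:der} show that $\beta_1^{(2)}(M)=0$ for every McDuff II$_1$ factor. We are not aware of an earlier proof of this, even for $R$.

\begin{remark*}
Among factors, the case that we leave open is that of non-McDuff II$_1$ factors with $\beta_1^{(2)}=0$. Lemmas~\ref{l:rank} and~\ref{l:commutant} below hold for all type II$_1$ algebras. They imply, for instance, that every homomorphism from $U(L(\F_n))$ to a separable group is continuous on each abelian subgroup.
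\end{remark*}

\section{Proofs}

Let $G=U(M)$. For a projection $p\in M$, let $G_p$ be the group of unitaries $v+(1-p)$ with $v\in U(pMp)$. A \emph{symmetry} is a self-adjoint unitary. The bracket $[x,y]$ always means $xy-yx$, and we write $\Delta(w)=\diag(w,w^{-1})$.

Fix a set $W=W^{-1}\sub G$ that is \emph{countably syndetic}, so that $G=\bigcup_{n\in\N}g_nW$ for some $g_n\in G$. If $u$ and $v$ lie in the same set $g_nW$, then $u^{-1}v\in W^2$. Under a homomorphism to a separable group, the preimage of a symmetric identity neighborhood is such a set. Therefore automatic continuity follows if a fixed power of every such $W$ is an identity neighborhood \cite[Proposition~2]{RSo}.

The first three lemmas require no assumption on $M$. The first is a form of the usual diagonal argument of the subject; compare \cite{RSo,T}.

\begin{lemma}\label{l:diag}
Let $\phi\colon\prod_{m,l\in\N}K_{m,l}\to G$ be a homomorphism defined on a full direct product of groups. Then there are $m,l$ such that $\phi(aba^{-1}b^{-1})\in W^8$ for all $a,b\in K_{m,l}$.
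\end{lemma}

\begin{proof}
For any homomorphism $\psi\colon\prod_nK_n\to G$, there is $n$ such that $\psi^{-1}(g_nW)$ projects onto $K_n$. Otherwise, choose $k_n\in K_n$ outside the projection for each $n$; then $\psi((k_n)_n)$ lies in no $g_nW$. For this $n$, the set $\psi^{-1}(W^2)$ also projects onto $K_n$.

Apply this first to the factors $K_m=\prod_lK_{m,l}$ to obtain $m$, and then to $\phi|_{K_m}$ to obtain $l$. Given $a,b\in K_{m,l}$, choose $\tilde a\in\phi^{-1}(W^2)$ with $K_m$-coordinate $a$, and $\tilde b\in K_m\cap\phi^{-1}(W^2)$ with $K_{m,l}$-coordinate $b$. Then $\tilde a\tilde b\tilde a^{-1}\tilde b^{-1}=aba^{-1}b^{-1}$.
\end{proof}

The use of products of conjugates to prove continuity goes back to van der Waerden and is central in \cite{DT}. We need it only for $SU(2)$.

\begin{lemma}\label{l:su2}
Let $O$ be a closed norm ball of positive radius around $1$ in $SU(2)$.
\begin{enumerate}
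\item If $c\in SU(2)\setminus\{\pm1\}$ and $S=\{xcx^{-1}yc^{-1}y^{-1}:x,y\in O\}$, then $S^2$ is a neighborhood of $1$.
\item The set $\{aba^{-1}b^{-1}:a,b\in O\}$ is a neighborhood of $1$.
\end{enumerate}
In both cases, the elements of $O$ used to express a given element can be chosen as Borel functions of it.
\end{lemma}

\begin{proof}
On pairs of conjugates of $c$, consider the map $(c_1,c_2)\mapsto c_1c_2^{-1}$. Up to translation, the image of its differential is the sum of the two planes in $\mathfrak{su}(2)$ orthogonal to the rotation axes of $\operatorname{Ad}c_1$ and $\operatorname{Ad}c_2$. It is thus a submersion wherever these axes differ. Hence $S$ has non-empty interior, and $S=S^{-1}$ gives (1). The set in (2) is connected and conjugation invariant, and it properly contains $\{1\}$. So it contains all elements of trace close to $2$. Finally, a continuous surjection between compact metric spaces has a Borel section.
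\end{proof}

The next lemma is a gliding hump argument, in the spirit of the automatic continuity proofs for derivations (see \cite{BKS}).

\begin{lemma}\label{l:hump}
Let $(s_n)_{n\in\N}$ be commuting symmetries in $M$, and put
\[
N_n=\{s_0,\dots,s_{n-1}\}'\cap M.
\]
There are $n$ and $\delta>0$ with the following property. For any identification $N_n=M_2(L)$ under which $s_n=\diag(1,-1)$, we have $\Delta(w)\in W^{24}$ whenever $w\in U(L)$ and $\nm{w-1}<\delta$.
\end{lemma}

\begin{proof}
Let $O_n=\{x\in U(N_n):\nm{x-1}\le2^{-n}\}$. Every product $x_0x_1x_2\cdots$ with $x_n\in O_n$ converges in norm. There are $n$ and $x_0,\dots,x_{n-1}$ such that every choice of $x_n\in O_n$ has a continuation whose product lies in $g_nW$. Indeed, otherwise we could choose the $x_n$ recursively so that their product lies in no $g_nW$.

Put $y=x_0\cdots x_{n-1}$. For each $x\in O_n$, there is $t_x\in U(N_{n+1})$ with $yxt_x\in g_nW$. Consequently,
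\[
(t_1^{-1}xt_1)(t_1^{-1}t_x)=(yt_1)^{-1}(yxt_x)\in W^2.
\]
Conjugation by $t_1$ permutes $O_n$. So for every $x\in O_n$, there is a unitary $t$ commuting with $s_n$ such that $xt\in W^2$.

Two of the unitaries $\exp(i\theta s_n)$, $0<\theta<1$, lie in the same set $g_mW$. Thus $c=\exp(i\theta s_n)\in W^2$ for some $\theta\in(0,1)$. It follows that
\[
xc^{\pm1}x^{-1}=(xt)c^{\pm1}(xt)^{-1}\in W^6\qquad(x\in O_n).
\]
Apply Lemma~\ref{l:su2}(1) to $\diag(e^{i\theta},e^{-i\theta})$ and the ball of radius $2^{-n}$. It gives $\delta>0$ such that, for $\lambda\in\T$ with $|\lambda-1|<\delta$, the matrix $\Delta(\lambda)$ is a product of four conjugates of $c^{\pm1}$ by Borel functions of $\lambda$ with values in that ball. Substitute $w$ for $\lambda$ by the Borel functional calculus.
\end{proof}

We first treat properly infinite algebras, for which we obtain a quantitative statement. For $B(\ell^2)$, it was proved in \cite{T} with exponent $506$.

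\begin{theorem}\label{th:infinite}
If $M$ is properly infinite, then $W^{288}$ is a neighborhood of the identity in $U(M)$.
\end{theorem}

In the next two lemmas, $M$ is properly infinite, and $\sim$ denotes Murray--von Neumann equivalence.

\begin{lemma}\label{l:corner}
There is a projection $q$ with $q\sim1-q\sim1$ and $G_q\sub W^8$.
\end{lemma}

\begin{proof}
Take pairwise orthogonal projections $p_{m,l}\sim1$. By Lemma~\ref{l:diag}, for one of them, say $p$, all group commutators in $G_p$ belong to $W^8$. Write $pMp=qMq\vt B(\ell^2(\Z))$ with $q=1\otimes e_{00}\sim1$. For $u\in U(qMq)$, let $a$ be the diagonal unitary with entry $u$ in the positions $k\ge0$ and $1$ elsewhere. Let $b$ be the forward shift. Then $aba^{-1}b^{-1}$ has entry $u$ in position $0$ and $1$ elsewhere.
\end{proof}

\begin{lemma}\label{l:complement}
Suppose that $f\sim1-f\sim1$ and $G_{1-f}\sub W^8$. Then $W^{44}$ contains a neighborhood of the identity in $G_f$.
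\end{lemma}

\begin{proof}
Let $B=fMf$ and $\Lambda=\bigoplus_\N\Z/2\Z$. Write $M=B\vt B(\ell^2(\Lambda))$ with $f=1\otimes e_{00}$, and identify $U(B)$ with $G_f$. Denote the translation of $\ell^2(\Lambda)$ by $h\in\Lambda$ by $T_h$.

\emph{Step 1: $W^{32}$ contains a norm ball around $1$ in $G_f$.}
Let $s_n=1\otimes\diag((-1)^{h_n})_{h\in\Lambda}$, and take $n,\delta$ from Lemma~\ref{l:hump}. Translation by the $n$th generator of $\Lambda$ anticommutes with $s_n$ and commutes with the other $s_j$. Together with $s_n$, it gives an identification $N_n=M_2(L)$ with $B\otimes1\sub L$. If $w\in U(B)$ and $\nm{w-1}<\delta$, then $\Delta(w\otimes1)\in W^{24}$. This unitary commutes with $f$ and acts as $w$ there. Multiplying by an element of $G_{1-f}$ proves the claim.

\emph{Step 2: if projections $r_m\in B$ decrease to $0$, then $G_{r_m}\sub W^{12}$ for some $m$.}
Choose uncountably many functions $h\colon\N\to\Lambda$, any two of which agree at only finitely many points. To each of them associate the unitary
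\[
v_h=(1-r_0)\otimes1+\sum_i(r_i-r_{i+1})\otimes T_{h(i)}.
\]
There are distinct $h,h'$ with $v=v_h^{-1}v_{h'}\in W^2$. If $h(i)\ne h'(i)$ for all $i\ge m$, then $v(r_m\otimes e_{00})v^*\le1-f$. Hence $G_{r_m}\sub v^{-1}G_{1-f}v\sub W^{12}$.

\emph{Step 3: every sequence $u_n\to1$ in $U(B)$ meets $W^{44}$.}
We use a version of the noncommutative Egorov theorem. Represent $B$ with a separating vector $\xi$, and pass to a subsequence with $\sum_n4^n\nm{(u_n-1)\xi}^2<\infty$. On its natural domain, the operator $A\colon\zeta\mapsto(2^n(u_n-1)\zeta)_n$ is closed. Its domain contains the dense subspace $B'\xi$, and $|A|$ is affiliated with $B$. The spectral projections $r_m=\chi_{(m,\infty)}(|A|)$ decrease to $0$. Choose $m$ by Step~2 and put $e=1-r_m\in B$. Then $\nm{(u_n-1)e}\le2^{-n}m$.

In particular, $\nm{u_neu_n^*-e}\to0$. So there are $y_n\in U(B)$ with $\nm{y_n-1}\to0$ such that $y_n^*u_n$ commutes with $e$ for large $n$. For such $n$,
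\[
u_n=\big(y_n(y_n^*u_ne+r_m)\big)\cdot\big(e+y_n^*u_nr_m\big).
\]
The first factor tends to $1$ in norm and the second lies in $G_{r_m}$. Thus eventually $u_n\in W^{32}W^{12}$. As $G_f$ is metrizable, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:infinite}]
Take $q$ from Lemma~\ref{l:corner}. Put $p_1=1-q$ and write $q=p_2+p_3$ with $p_2\sim p_3\sim1$. For $j\in\{2,3\}$ and $x\in p_jMp_1$, define
\[
\rho(x)=(1+x-x^*)(1+x^*x+xx^*)^{-1/2}\in G_{p_1+p_j}.
\]
Write $w_{ij}=p_iwp_j$. If $w_{11}$ is invertible in $p_1Mp_1$ and $x=w_{j1}w_{11}^{-1}$, then
\begin{equation}\label{eq:givens}
(\rho(x)^*w)_{j1}=0,\qquad(\rho(x)^*w)_{11}=(1+x^*x)^{1/2}w_{11}.
\end{equation}

Let $u\in G$, and let $w$ be its cube root with argument in $(-\pi/3,\pi/3]$. Then $\operatorname{Re}w\ge1/2$, so $w_{11}$ has an inverse of norm at most $2$. The operation \eqref{eq:givens} preserves this bound. Apply it with $j=2$ and then with $j=3$. We obtain $a\in G_{p_1+p_2}$ and $b\in G_{p_1+p_3}$ such that the only non-zero entry in the first column of $b^*a^*w$ is the invertible $(1,1)$ entry. This unitary therefore commutes with $p_1$. Absorbing its $(1,1)$ entry into $b$, we get
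\[
u=(abc)^3,\qquad a\in G_{1-p_3},\quad b\in G_{1-p_2},\quad c\in G_q.
\]
If $u\to1$ strongly, then $w\to1$ strongly. The two operators $x$ are bounded by $2$ and tend to $0$ $*$-strongly, so $a,b\to1$. By Lemma~\ref{l:complement}, every $u$ sufficiently close to $1$ belongs to $(W^{44}W^{44}W^8)^3=W^{288}$.
\end{proof}

We now turn to finite algebras. Let $M$ be of type II$_1$, with a faithful normal tracial state $\tau$. For $x\in\Aff(M)$, let $\rk(x)$ be the trace of the support projection of $x$. Then $\rk(x+y)\le\rk(x)+\rk(y)$ and $\rk(xy)\le\min(\rk(x),\rk(y))$. The \emph{rank metric} is $\rk(x-y)$. The subadditive function
\[
\nm{x}_0=\inf\{\nm{b}_2+\rk(x-b):b\in M\}
\]
defines the measure topology, in which $\Aff(M)$ is a complete topological algebra~\cite{N}. We use the same notation in matrix algebras, with the normalized trace. We need two facts about an arbitrary type II$_1$ algebra.
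\begin{itemize}
\item[(K)] For every $k\ge1$, every maximal abelian $*$-subalgebra contains $k$ orthogonal projections with sum $1$ that are equivalent in the algebra (Kadison~\cite{K}).
\item[(S)] Every unitary is a product of six symmetries (Bhat--Nayak--Shankar \cite[Theorem~3.9]{BNS}).
\end{itemize}

Analogues of the following lemma are known for full groups \cite{KT} and for unit groups of continuous rings \cite{BS}.

\begin{lemma}\label{l:rank}
There is $\eps>0$ such that every $u\in G$ with $\rk(u-1)<\eps$ lies in $W^{96}$.
\end{lemma}

\begin{proof}
We first claim that for every sequence $(e_i)$ of pairwise orthogonal projections, there is $n$ such that
\begin{equation}\label{eq:tails}
1-2\sum_{i\in I}e_i\in W^8\qquad\text{for all }I\sub\{n,n+1,\dots\}.
\end{equation}
In each non-zero $e_iMe_i$, choose commuting unital copies of $M_2(\C)$ indexed by the finitely many pairs $(m,l)$ with $m+l\le i$. They define a homomorphism $\prod_{m,l}K_{m,l}\to G$, where $K_{m,l}=\prod_{i\ge m+l}U(2)$. Since $-1$ is a group commutator in $U(2)$, Lemma~\ref{l:diag} gives the claim.

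By (S), applied in the corner supporting $u-1$, it suffices to show that $1-2p\in W^{16}$ for all projections $p$ of small trace. Suppose instead that $\sum_n\tau(p_n)<\infty$ and $1-2p_n\notin W^{16}$ for all $n$. Put $r_n=\bigvee_{k\ge n}p_k$, so that $\tau(r_n)\to0$. For fixed $n$, the projections $p_{n,i}=p_n\wedge(1-r_i)$ increase to $p_n$, because $\tau(p_n-p_{n,i})\le\tau(r_i)$. Applying \eqref{eq:tails} to their successive differences, we find $i>n$ with $1-2(p_n-p_{n,i})\in W^8$. The projection $p_n'=p_{n,i}$ then satisfies $p_n'\le r_n-r_i$ and $1-2p_n'\notin W^8$. A subsequence of $(p_n')$ is pairwise orthogonal, which contradicts \eqref{eq:tails} for singletons $I$.
\end{proof}

Call a sequence $(s_n)$ of commuting symmetries a \emph{Rademacher sequence} if each $s_n$ is unitarily conjugate to $-s_n$ in $N_n=\{s_0,\dots,s_{n-1}\}'\cap M$. Call a subset of $M$ \emph{reducible} if it commutes with some Rademacher sequence. There are three sources of examples.

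First, the relative commutant of a unital copy of $R$ is reducible. Second, every abelian von Neumann subalgebra is reducible: enlarge it to a maximal abelian one, and choose the $s_n$ there recursively by applying (K) to the type II$_1$ algebras $N_n$. Third, the algebra generated by two projections is reducible. Indeed, it has the form $B_0\oplus M_2(B_1)$ with $B_0,B_1$ abelian \cite{H}. The corresponding corners of $M$ are of the form $L_0$ and $M_2(L_1)$ with $B_i\sub L_i$, and we apply the abelian case in $L_0$ and in $L_1$.

\begin{lemma}\label{l:commutant}
Let $(s_n)$ be a Rademacher sequence and $B=\{s_n:n\in\N\}'\cap M$. Then $W^{360}$ contains a neighborhood of the identity in $U(B)$.
\end{lemma}

\begin{proof}
Take $n,\delta$ from Lemma~\ref{l:hump} and $\eps$ from Lemma~\ref{l:rank}. By cutting its spectrum, we can write any $u\in U(B)$ with $\nm{u-1}_2$ sufficiently small as $u'u''$, where $u'\in U(B)$ is as close to $1$ in norm as we wish and $\rk(u''-1)<\eps$. So it suffices to show that $W^{264}$ contains all $u\in U(B)$ close to $1$ in norm.

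Write $N_n=M_2(L)$ with $s_n=\diag(1,-1)$. Since $u\in N_{n+1}$, we have
\[
u=\diag(u_1,u_2)=\diag(v,1)\Delta(u_2^{-1}),\qquad v=u_1u_2.
\]
The last factor lies in $W^{24}$. Fix an integer $k>1/\eps$. By (K), we can write $L=M_k(L_1)$ so that $v=\diag(v_1,\dots,v_k)$. Put $w_0=1$. For $1\le j<k$, put $w_j=v_jw_{j-1}$ if $j$ is odd, and $w_j=w_{j-1}v_j$ if $j$ is even. Then $\nm{w_j-1}\le k\nm{v-1}$. Let $v'\in U(L)$ have the block $\Delta(w_j)$ in the positions $j,j+1$ for every odd $j<k$, and $1$ in any remaining diagonal position. Define $v''$ in the same way using the even $j$ with $2\le j<k$. Then $v'v''$ agrees with $v$ except possibly in the last diagonal entry, so
\[
\diag(v,1)\in\diag(v',1)\diag(v'',1)W^{96}.
\]
Apply Lemma~\ref{l:su2}(2) and the functional calculus in each block. If $\nm{u-1}$ is small enough, each of $v',v''$ has the form $aba^{-1}b^{-1}$ with $a,b\in U(L)$ at distance less than $\delta/2$ from $1$. Finally,
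\begin{equation}\label{eq:whitehead}
\diag(aba^{-1}b^{-1},1)=\Delta(a)\Delta(b)\Delta(a^{-1}b^{-1}),
\end{equation}
and this belongs to $W^{72}$. Thus $u\in W^{72+72+96+24}=W^{264}$.
\end{proof}

The next three lemmas contain the algebraic part of the proof. They exploit approximate solutions of the Heisenberg relation in the rank metric; for exact solutions in $\Aff(R)$, see Thom--Wang~\cite{TW}. The point here is to solve infinitely many commutator equations with one operator in common. At each step, a perturbation that is small in measure protects the equations already solved.

A family of matrices is \emph{triangularizable} if its members are upper triangular in a common basis, not necessarily an orthonormal one.

\begin{lemma}\label{l:step}
Let $D=M_d(\C)$, let $z_1,\dots,z_k\in D$ be a triangularizable family, and let $\gamma\in D$ and $\eps>0$. There are a full matrix algebra $F\ne\C$, an element $\sigma\in D\otimes F$, and a triangularizable family $t_1,\dots,t_k,t\in F$ such that $\nm{\sigma}<\eps$,
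\[
\rk([\sigma,1\otimes t]-\gamma\otimes1)<\eps,
\]
and, for $1\le j\le k$,
\[
\nm{t_j}_0<\eps,\qquad[\sigma,z_j\otimes1+1\otimes t_j]=0.
\]
\end{lemma}

\begin{proof}
Let $V$ be the space of complex polynomial functions on $D$ of degree at most $n$, where $n\ge1$. View $\C^d\otimes V$ as the space of $\C^d$-valued polynomials. Define $\sigma$ on it by $(\sigma f)(X)=Xf(X)$, discarding the terms of degree $n+1$. Define operators on $V$ by
\[
(t_j^0f)(X)=-df_X([z_j,X]),\qquad(tf)(X)=-df_X(\gamma).
\]
The operators $t_j^0$ preserve homogeneous components. By the Leibniz rule, $\sigma$ commutes with $z_j\otimes1+1\otimes t_j^0$, and $[\sigma,1\otimes t]f=\gamma f$ whenever $\deg f<n$. These $f$ form a subspace of relative codimension $d^2/(n+d^2)$. Fix $n$ so that this is less than $\eps$.

The $z_j$ generate a solvable Lie algebra, and $t_j^0$ is the image of $z_j$ under the differential of the conjugation action of $GL_d(\C)$ on $V$. By Lie's theorem, the $t_j^0$ are triangularizable on each homogeneous component. The operator $t$ lowers degrees. Ordering the components by degree, we obtain a basis $(f_i)$ of $V$ in which $t$ and all $t_j^0$ are upper triangular. Let $\lambda_{ij}$ be the $i$th diagonal entry of $t_j^0$.

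Fix an integer $K>2/\eps$ and put $\tilde V=V\otimes(\C^K)^{\otimes k}$. Let $h_j$ act as $\diag(1,2,\dots,K)$ on the $j$th copy of $\C^K$. Set $t_j=t_j^0\otimes1+1\otimes h_j$, and extend $\sigma$ and $t$ by the identity on the new factors. The commutation relations, the rank estimate, and triangularizability all persist. None of them depends on an inner product on $\tilde V$, and we now choose one that makes the $t_j$ small.

With respect to the blocks $f_i\otimes(\C^K)^{\otimes k}$, the operator $t_j$ is upper triangular with diagonal blocks $\lambda_{ij}+h_j$. On the $j$th copy of $\C^K$, the operator $\lambda_{ij}+h_j$ has distinct eigenvalues. It is therefore similar to a companion matrix, which is a nilpotent shift plus a matrix of rank at most one. By rescaling the basis, we can give the shift norm less than $\eps/4$. For each $i$, choose such a basis in each of the $k$ copies of $\C^K$, and use the tensor product basis in the $i$th block. Now multiply the basis of the $i$th block by $\kappa^i$. This leaves the diagonal blocks of each $t_j$ unchanged, while the other blocks tend to $0$ as $\kappa\to0$. Fix a small $\kappa>0$ and declare the resulting basis orthonormal. In $F=B(\tilde V)$, each $t_j$ is then the sum of an operator of norm less than $\eps/2$ and one of normalized rank at most $1/K$. Hence $\nm{t_j}_0<\eps$.

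Finally, replace $(\sigma,t)$ by $(c\sigma,c^{-1}t)$ for a small $c>0$.
\end{proof}

Infinite tensor products below are von Neumann algebra tensor products with respect to the traces.

\begin{lemma}\label{l:linear}
Let $\eta>0$. There are full matrix algebras $F_1,F_2,\ldots\ne\C$ such that, with
\[
D_k=F_1\otimes\dots\otimes F_k,\qquad R_0=\bigotimes_kF_k,\qquad P=\bigotimes_{k\text{ even}}F_k\sub R_0,
\]
there exist:
\begin{enumerate}
\item an orthonormal basis $\gamma_1=1,\gamma_2,\dots$ of $L^2(R_0)$ such that each $D_k$ is spanned by an initial segment;
\item elements $\alpha\in R_0$ and $z_j\in\Aff(P)$ such that $\sum_j\rk([\alpha,z_j]-\gamma_j)<\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $D_0=\C$ and $\alpha^{(0)}=0$. After $k$ steps, we will have $D_{2k}$, an element $\alpha^{(k)}\in D_{2k}$, and a triangularizable family $z_1^{(k)},\dots,z_k^{(k)}$ in $F_2\otimes F_4\otimes\dots\otimes F_{2k}$.

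Put $F_{2k+1}=M_2(\C)$. Extend the basis constructed so far to $D_{2k}$ and then to $D_{2k+1}$. As $\dim D_{2k+1}\ge k+1$, the element $\gamma_{k+1}\in D_{2k+1}$ is now defined. Apply Lemma~\ref{l:step} to $D_{2k+1}$, the $z_j^{(k)}$, and $\gamma_{k+1}$, with $\eps=2^{-k-1}\eta$. Let $F_{2k+2}$ be the resulting algebra $F$. Suppressing tensor factors $1$, put
\[
\alpha^{(k+1)}=\alpha^{(k)}+\sigma,\qquad z_j^{(k+1)}=z_j^{(k)}+t_j\quad(j\le k),\qquad z_{k+1}^{(k+1)}=t.
\]
The new family is triangular in a lexicographically ordered tensor product basis. Since $\alpha^{(k)}$ commutes with $F_{2k+2}$,
\[
[\alpha^{(k+1)},z_j^{(k+1)}]=[\alpha^{(k)},z_j^{(k)}]\quad(j\le k),\qquad[\alpha^{(k+1)},z_{k+1}^{(k+1)}]=[\sigma,t].
\]
The sequence $\alpha^{(k)}$ converges in norm to some $\alpha\in R_0$. For each $j$, the sequence $z_j^{(k)}$ converges in measure to some $z_j\in\Aff(P)$. By continuity of multiplication, $[\alpha,z_j]=[\alpha^{(j)},z_j^{(j)}]$, and this differs from $\gamma_j$ by an operator of rank less than $2^{-j}\eta$.
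\end{proof}

From now on, suppose that $M\cong M\vt R$. Choose full matrix algebras $E_i\ne\C$, $i\in\N$, with every size at least $2$ occurring infinitely often. By the uniqueness of the hyperfinite II$_1$ factor, we can write
\[
M=M_2(N),\qquad N=Q\vt\bigotimes_{i\in\N}E_i,
\]
with $Q$ finite, and use the product trace. For infinite $I\sub\N$, put
\[
B_I=Q\vt\bigotimes_{i\notin I}E_i.
\]
The algebra $M_2(B_I)$ commutes with $\bigotimes_{i\in I}E_i\cong R$, so it is reducible.

\begin{lemma}\label{l:dense}
For all $x\in N$ and $\eta>0$, there are infinite sets $I',I''\sub\N$ and elements $a\in B_{I'}$, $b\in B_{I''}$ such that $\rk(x-[a,b])<\eta$.
\end{lemma}

\begin{proof}
Take the objects given by Lemma~\ref{l:linear} for $\eta/2$. Choose $b_j\in P$ with $\rk(z_j-b_j)\le2^{-j}$, and $\eps_j>0$ with $\eps_j\nm{b_j}_2\le2^{-j}$. The algebras $Q_n=Q\otimes\bigotimes_{i<n}E_i$ increase and have dense union in $L^2(N)$. We can therefore choose $i_1<i_2<\cdots$ such that $E_{i_k}\cong F_k$, the set $I=\{i_k:k\ge1\}$ has infinite complement, and
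\[
\operatorname{dist}_{L^2}(x,Q_{i_k})\le\min\{\eps_j:\gamma_j\in D_k\setminus D_{k-1}\}.
\]
Identify $N$ with $B_I\vt R_0$. In $L^2(N)$, and hence in measure, we have
\[
x=\sum_jx_j\otimes\gamma_j,\qquad x_j=(\mathrm{id}\otimes\tau)\big(x(1\otimes\gamma_j^*)\big)\in B_I.
\]
Since $Q_{i_k}\sub B_I\otimes D_{k-1}$, we get $\nm{x_j}_2\le\eps_j$ for $j\ge2$. Thus $\nm{x_j\otimes z_j}_0\le2^{1-j}$ for $j\ge2$, and the series $z=\sum_jx_j\otimes z_j$ converges in $\Aff(B_I\vt P)$. Note that $B_I\vt P=B_{I''}$ for $I''=\{i_k:k\text{ odd}\}$.

Put $I'=\N\setminus I$ and $a=1\otimes\alpha\in B_{I'}$. Then
\[
[a,z]-x=\sum_jx_j\otimes([\alpha,z_j]-\gamma_j).
\]
The support of this sum lies under the join of the supports of its terms, so its rank is less than $\eta/2$. It remains to choose $b\in B_{I''}$ with $\rk(z-b)<\eta/4$.
\end{proof}

We return to homomorphisms. The Hausdorff quotient of a separable group embeds in a product of second countable groups \cite{G}, hence in a product of Polish groups. So it is enough to consider a homomorphism $\pi\colon G\to H$ with $H$ Polish. Lemmas~\ref{l:rank} and~\ref{l:commutant} give the following for $u_n,u\in G$.
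\begin{itemize}
\item[(a)] If $\rk(u_n-u)\to0$, then $\pi(u_n)\to\pi(u)$.
\item[(b)] If $u_n\to u$ strongly and $\{u_n:n\in\N\}$ is reducible, then $\pi(u_n)\to\pi(u)$.
\end{itemize}

Call $X\sub G$ \emph{tame} if the graph of $\pi|_X$ is an analytic subset of $G\times H$. Countable unions of tame sets are tame, and so is the subgroup generated by a tame set. Let $X^+$ be the set of strong limits in $G$ of reducible sequences from $X$. If $X$ is tame, then so is $X^+$. Indeed, by (b), a pair $(u,h)$ is in the graph of $\pi|_{X^+}$ exactly when it is the limit of a sequence $(u_n,h_n)$ in the graph of $\pi|_X$ with $\{u_n:n\in\N\}$ reducible. Reducibility of a sequence is an analytic condition: it asserts the existence of symmetries and conjugating unitaries satisfying countably many equations. In the same way, (a) shows that the closure of a tame set in the rank metric on $G$ is tame.

Define subgroups of $G$ by
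\[
\Gamma_0=\bigcup_nU\Big(M_2\Big(Q\otimes\bigotimes_{i<n}E_i\Big)\Big),\qquad\Gamma_{j+1}=\langle\Gamma_j\cup\Gamma_j^+\rangle,\qquad\Gamma=\bigcup_j\Gamma_j.
\]
(Thom~\cite{Th} uses a similar closure, under limits in abelian subalgebras, to study derivations.) By (b), $\pi$ is continuous on each of the closed subgroups whose union is $\Gamma_0$. Hence $\Gamma$ is tame. For infinite $I$, the group $\Gamma_0\cap M_2(B_I)$ is reducible, and it is dense in $U(M_2(B_I))$ by the Kaplansky density theorem. Therefore
\begin{equation}\label{eq:BI}
U(M_2(B_I))\sub\Gamma.
\end{equation}

To use Lemma~\ref{l:dense}, we have to recover addition from the group. As in von Neumann's coordinatization, we represent operators by their graphs. The invertible elements of $M$ act on projections: $g\cdot r$ is the range projection of $gr$. For unitary $g$, this is conjugation. Put
\[
e=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad\mathcal L=\{ueu^*:u\in\Gamma\}.
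\]

\begin{lemma}\label{l:GL}
The set $\mathcal L$ is invariant under $GL_2(\C)\sub M_2(N)$.
\end{lemma}

\begin{proof}
Since $U(2)\sub\Gamma$, the singular value decomposition reduces us to $g=e+\lambda(1-e)$ with $\lambda>0$. Let $r\in\mathcal L$. The circle groups $\{\exp(ite)\}$ and $\{\exp(itr)\}$ lie in a common $\Gamma_j$. They generate a reducible group, so its closure $Y$ is contained in $\Gamma$. By the Lie--Trotter product and commutator formulas,
\[
\mathfrak y=\{x\in M:x^*=-x\text{ and }\exp(tx)\in Y\text{ for all real }t\}
\]
is a norm-closed real Lie algebra. It contains $ie$ and $ir$.

By the two projections theorem \cite{H}, the unital von Neumann algebra generated by $e$ and $r$ is the direct sum of an abelian algebra and an algebra $L^\infty((0,\pi/2),\mu;M_2(\C))$, either of which may be zero. In the second summand, $e=\diag(1,0)$ and $r(\theta)$ is the projection onto $\C(\cos\theta,\sin\theta)$. Let $J_r$ be zero in the first summand and the constant matrix $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ in the second. For a bounded scalar function $\varphi$, a direct computation gives
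\[
[ie,ir]=\tfrac12\sin(2\theta)J_r,\qquad[ie,[ir,\varphi(\theta)J_r]]=-\cos(2\theta)\varphi(\theta)J_r.
\]
By the Weierstrass theorem, $\mathfrak y$ contains $\varphi(\theta)J_r$ for every real continuous $\varphi$ on $[0,\pi/2]$ that vanishes at the endpoints. Take $\varphi(\theta)=\arctan(\lambda\tan\theta)-\theta$ and $u=\exp(\varphi(\theta)J_r)\in\Gamma$. In the second summand, both $uru^*$ and $g\cdot r$ project onto $\C(\cos\theta,\lambda\sin\theta)$. In the first, both equal $r$. Hence $g\cdot r=uru^*\in\mathcal L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
A homomorphism on a product of two groups is continuous if it is continuous on each factor. By Theorem~\ref{th:infinite}, we may therefore assume that $M$ is finite and keep the notation above. Let $\overline\Gamma$ be the closure of $\Gamma$ in $G$ for the rank metric. It is a tame subgroup, and we show that $\overline\Gamma=G$.

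Let $\Gamma_N=\{w\in U(N):\diag(1,w)\in\Gamma\}$. Since this is a group, its linear span $\mathcal A$ is an algebra. By \eqref{eq:BI}, $\mathcal A$ contains every $B_I$. By Lemma~\ref{l:dense}, it is dense in $N$ for the rank metric. For $x\in N$, put
\[
\ell(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad r(x)=\ell(x)\cdot e,
\]
so that $r(x)$ is the projection onto the graph of $x$. For $w\in\Gamma_N$ and $\lambda\in\C$, the element $\ell(\lambda w)=\diag(1,w)\ell(\lambda)\diag(1,w)^{-1}$ preserves $\mathcal L$ by Lemma~\ref{l:GL}. Since $\ell(x+y)=\ell(x)\ell(y)$, we get $r(x)\in\mathcal L$ for all $x\in\mathcal A$. As $2e-1\in\Gamma$, it follows that $2r(x)-1\in\Gamma$ for all $x\in\mathcal A$.

The graphs of $x$ and $y$ coincide over $\ker(x-y)$. Thus $r(x)$ and $r(y)$, both of trace $1/2$, have a common subprojection of trace $(1-\rk(x-y))/2$. This gives $\rk(r(x)-r(y))\le\rk(x-y)$. Consequently, $2r(x)-1\in\overline\Gamma$ for all $x\in N$. In particular, for every $w\in U(N)$,
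\[
\Delta(w)=\begin{pmatrix}0&1\\1&0\end{pmatrix}\begin{pmatrix}0&w^*\\w&0\end{pmatrix}=(2r(1)-1)(2r(w)-1)\in\overline\Gamma.
\]
Every symmetry $1-2p\in N$ is a group commutator, because $pNp$ contains a unital copy of $M_2(\C)$ if $p\ne0$. By (S) and \eqref{eq:whitehead}, $\overline\Gamma$ contains $\diag(w,1)$ for every $w\in U(N)$. Hence it contains all diagonal unitaries of $M_2(N)$.

Now let $u\in G$ with $\nm{u-1}<1$. Then $ueu^*=r(x)$ for $x=u_{21}u_{11}^{-1}$. As $N$ is finite, $x=v|x|$ with $v$ unitary. Put $h=\arctan|x|$ and $y=\diag(1,v)\exp(J\otimes h)$. Then $yey^*=r(x)$, so $y^{-1}u$ is diagonal. Moreover, $\exp(J\otimes h)$ is conjugate to $\Delta(\exp(ih))$ by an element of $U(2)$, so $y\in\overline\Gamma$. Thus $u\in\overline\Gamma$. Such unitaries $u$ generate $G$, and so $\overline\Gamma=G$.

We have shown that the graph of $\pi$ is analytic. A map between Polish spaces with analytic graph is Borel, and a Borel homomorphism between Polish groups is continuous \cite[14.12 and 9.10]{Ke}.
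\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:injective}]
By Connes's theorem \cite{C}, an injective algebra of type II$_1$ is the tensor product of its center with $R$. So Theorem~\ref{th:main} applies if there is no finite type~I summand.

Conversely, suppose that $M$ has a non-zero summand $M_n(A)$ with $A$ abelian. Choose a discontinuous character $\chi$ of $\T$. Since $\T$ is divisible, $\chi$ extends to a character of the abelian group $U(A)$. Compose this extension with the projection onto the summand and the determinant. The resulting homomorphism $U(M)\to\T$ restricts on scalars to the discontinuous map $\lambda\mapsto\chi(\lambda^n)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:der}]
Give $E=\Aff(M\vt M^{\mathrm{op}})$ the measure topology and the bimodule structure $a\xi b=(a\otimes b^{\mathrm{op}})\xi$. The additive group of $E$ is Polish, and $U(M)/\T$ acts continuously on it by $\xi\mapsto u\xi u^*$. For a complex-linear derivation $\partial\colon M\to E$, the Leibniz rule shows that
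\[
U(M)\to E\rtimes(U(M)/\T),\qquad u\mapsto(\partial(u)u^*,u\T)
\]
is a homomorphism. It is trivial on scalars. By hypothesis it is continuous, so $\partial$ is continuous on $U(M)$.

A self-adjoint contraction $a$ equals $(u-u^*)/2i$ for the unitary $u=(1-a^2)^{1/2}+ia$, which tends to $1$ as $\nm{a}\to0$. Hence $\partial$ is continuous from the norm topology to the measure topology. By \cite[Theorem~1]{PV}, every derivation $M\to E$ with this continuity property is inner. Finally, $\beta_1^{(2)}(M)$ is the dimension of the module of all derivations $M\to E$ modulo the inner ones \cite[Sections~3 and~4]{Th}, so it is zero.
\end{proof}

\end{document}
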